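\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title[Self-testing infinite-dimensional states]{Self-testing all states of infinite Schmidt rank\\ in a single finite Bell scenario}
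\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{self-testing, Bell correlation, infinite-dimensional entanglement, weighted shift}
\subjclass[2020]{Primary: 81P40; Secondary: 46L30, 47B37.}

\begin{abstract}
A Bell correlation \emph{self-tests} a quantum state if every way of producing the correlation uses that state, up to local isometries and an ancilla. Coladangelo, Goh and Scarani proved that every finite-dimensional pure entangled state of two parties can be self-tested. Their experiment grows with the dimension, so that it is no longer finite for a state of infinite Schmidt rank.

We prove that every pure bipartite state of infinite Schmidt rank is robustly self-tested by a correlation with finitely many inputs and outputs. Nothing is assumed about the Schmidt coefficients, and the same Bell scenario works for all states: there is an absolute constant $n$ such that $n$ inputs per party suffice, with two outputs for one party and three for the other. In particular, there is a finite correlation which certifies infinite entanglement entropy. By contrast, no fixed scenario self-tests all entangled states of finite Schmidt rank. The proof imposes algebraic relations between weighted shift operators by means of Bell tests, and uses finitely many such relations to decode the Schmidt coefficients from the digits of finitely many real numbers.
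\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{two-mode squeezed vacuum} with parameter $0<\alpha<1$ is the unit vector
\begin{equation}\label{tmsv}
\sqrt{1-\alpha^2}\,\sum_{k=1}^\infty \alpha^{k-1}\,\ket{k}\otimes\ket{k}\;\in\;\ell^2\otimes\ell^2 .
\end{equation}
Coladangelo and Stark~\cite{cs18} found measurements on this state, with at most five inputs and three outputs per party, whose statistics cannot be reproduced in finite dimensions. Thus a finite table of probabilities can reveal that two parties share infinitely many Schmidt coefficients. Their measurements test pairs of neighbouring levels, and finitely many outputs are enough because the ratio of neighbouring coefficients is always the same.

A general pure state of infinite Schmidt rank has no such regularity. Up to local isometries, it is
\begin{equation}\label{state}
\psi_\lambda=\sum_{k=1}^\infty\lambda_k\,\ket{k}\otimes\ket{k},\qquad \lambda_1\ge\lambda_2\ge\ldots>0,\qquad \sum_k\lambda_k^2=1,
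\end{equation}
and so it depends on infinitely many independent real parameters. Can a finite table of probabilities determine all of them? In the terminology of Mayers and Yao~\cite{my,review}, this asks whether $\psi_\lambda$ can be \emph{self-tested}. For entangled states of finite Schmidt rank $d$, the answer is positive by a theorem of Coladangelo, Goh and Scarani~\cite{cgs}; see~\cite{multi} for more than two parties. That construction has $d$ outputs, and its variants for infinite rank have infinitely many outputs or infinitely many inputs~\cite{cs17}. Self-tests of constant size are known for maximally entangled states of unbounded finite dimension~\cite{fu,mps,volcic}. In infinite dimensions, the closest result of which we are aware is due to Yang and Qian~\cite{yq}, who give a Bell inequality all of whose pure tensor product maximizers contain one particular state of infinite Schmidt rank. There is also Harris's rigidity theorem for exact embezzlement~\cite{harris}, which concerns a protocol with quantum outputs. As far as we know, the question has remained open for general $\lambda$.

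Here we answer it positively, in a uniform way: there is one finite Bell scenario in which every state~\eqref{state} is robustly self-tested (Theorem~\ref{main}). The coefficients may be uncomputable, may have any multiplicities, and may decay arbitrarily fast or slowly. It follows that a finite correlation can certify infinite entanglement entropy (Corollary~\ref{entropy}). We also observe that the corresponding statement for finite Schmidt rank is false (Proposition~\ref{finite}), so that infinite-dimensional states are in this respect easier to certify than finite-dimensional ones.

The proof has two parts. The first is a method for imposing algebraic relations on the operators of one party (Proposition~\ref{calculus}). For synchronous games, Fritz~\cite[Section~2]{fritz} showed how to impose relations between projections by adjoining auxiliary generators, and that three outputs suffice once long relations are broken into short ones. We use auxiliary generators in the same manner. However, synchronous correlations come from tracial states~\cite{psstw}, while the reduced state of $\psi_\lambda$ is not tracial, and so the individual tests have to be different. In the second part, we write down finitely many relations which force the Schmidt coefficients (Section~\ref{storing}). Here we borrow a device from analog computation, namely reading an infinite string of bits off a point in the Cantor set~\cite{ss}. The main difficulty is to exclude strategies which follow the intended one for finitely many levels and then stop (Lemma~\ref{nonterm}).

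\subsubsection*{Conventions} We write $\ell^2=\ell^2(\N)$ with $\N=\{1,2,\ldots\}$. An \emph{effect} is an operator between $0$ and $1$, and measurements are general POVMs. The entries of a diagonal operator $x$ on $\ell^2$ are denoted $x_k$. A \emph{bounded number} of things means at most some absolute constant, independent of $\lambda$.

\subsubsection*{Caveat} We certify the state, and make no claim about certifying the measurements. Our robustness statement is qualitative. We have not tried to keep the number of inputs small, and the construction is not meant as a practical experiment.

\section{Self-testing and a reformulation in terms of one party}

A \emph{strategy} consists of a unit vector $\psi\in\H_A\otimes\H_B\otimes\H_E$ together with POVMs $(A^x_a)_a$ on $\H_A$ for Alice and $(B^y_b)_b$ on $\H_B$ for Bob, where the inputs $x,y$ and outputs $a,b$ range over finite sets. The Hilbert spaces are arbitrary, and the environment $\H_E$ accounts for mixed states. The \emph{correlation} of the strategy is
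\[
p(a,b|x,y)=\langle\psi,(A^x_a\otimes B^y_b\otimes1)\psi\rangle .
\]

\begin{defn}\label{selftest}
A correlation $p$ \emph{self-tests} $\psi_\lambda$ if it is produced by some POVMs on $\psi_\lambda$, and if for every strategy with correlation $p$ there are isometries $V_A:\H_A\to\ell^2\otimes\K_A$ and $V_B:\H_B\to\ell^2\otimes\K_B$ and a unit vector $\xi\in\K_A\otimes\K_B\otimes\H_E$ such that
\begin{equation}\label{extract}
(V_A\otimes V_B\otimes1)\psi=\psi_\lambda\otimes\xi .
\end{equation}
The self-test is \emph{robust} if for every $\eta>0$ there is $\delta>0$ such that~\eqref{extract} can be achieved up to an error of norm at most $\eta$ for every strategy whose correlation is within $\delta$ of $p$.
\end{defn}

\begin{thm}\label{main}
There is $n\in\N$ such that every pure bipartite state of infinite Schmidt rank is robustly self-tested by a correlation with $n$ inputs per party, two outputs for Alice and three outputs for Bob.
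\end{thm}

From now on we fix $\lambda$ as in~\eqref{state}, and write $\rho=\sum_k\lambda_k^2\ket{k}\bra{k}$ for the reduced state.

\subsection{Models}

Bob's measurements will matter only through the states that they prepare for everyone else. This suggests the following definition.

\begin{defn}
A \emph{model} consists of a von Neumann algebra $\M$, a normal state $\varphi$ on $\M$, and a unital von Neumann subalgebra $\M_0$ on which $\varphi$ is faithful, together with an effect $P\in\M_0$ for each input of Alice, and a decomposition $\varphi=\sigma_++\sigma_-+\sigma_0$ into positive functionals for each input of Bob. Its \emph{correlation} is the table of all the numbers $\sigma_b(P)$ and $\sigma_b(1-P)$.
\end{defn}

\begin{ex}\label{strat}
Given a strategy with two and three outputs, replace $\H_A$ by the support of Alice's reduced state and compress her effects to it. This leaves the correlation unchanged. We obtain a model with $\M=\B(\H_A\otimes\H_E)$ and $\M_0=\B(\H_A)\otimes1$, where $\varphi(c)=\langle\psi,c\,\psi\rangle$ and $\sigma_b(c)=\langle\psi,cB^y_b\psi\rangle$.
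\end{ex}

\begin{ex}\label{ideal}
An \emph{ideal model} is one with $\M=\M_0=\B(\ell^2)$ and $\varphi=\tr(\rho\,\cdot\,)$. An input of Bob is then a decomposition $\rho=\tau_++\tau_-+\tau_0$ into positive operators. We have $\tau_b=\rho^{1/2}F_b\,\rho^{1/2}$ for a POVM $(F_b)$, and Bob realizes the decomposition by measuring the transposes of the $F_b$~\cite{hjw}. Hence the correlation of an ideal model is produced by POVMs on $\psi_\lambda$.
\end{ex}

What we actually prove is that every model splits off $\rho$ as a tensor factor:

\begin{thm}\label{algebraic}
There is an ideal model with a bounded number of inputs such that the following holds in every model with the same correlation. There are a projection $R\in\M_0$, a state $\varphi_0$ on $R\M R$, and elements $U_a\in\M_0$ for $a\in\N$, such that
\begin{equation}\label{product}
U_a^*U_b=\delta_{ab}R,\qquad\sum_aU_aU_a^*=1,\qquad\varphi(U_acU_b^*)=\delta_{ab}\,\lambda_a^2\,\varphi_0(c)\quad\forall c\in R\M R.
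\end{equation}
\end{thm}

By adding trivial inputs, we can make the number of inputs the same for both parties and for all $\lambda$. Theorem~\ref{main} then follows by standard arguments, which we give in Appendix~\ref{app}.

\subsection{Reasoning about models}

We build the ideal model by adding inputs step by step. ``The model'' always means an arbitrary model with the same correlation as the finished ideal model, and $\hat P$ is the effect in the model which corresponds to the ideal effect $P$. A linear combination of entries of the correlation is called \emph{observed}; it has the same value in the model as in the ideal model. Conclusions drawn from observed numbers remain valid when further inputs are added.

For a positive functional $\sigma$ on $\M$, the set $L(\sigma)=\{a\mid\sigma(a^*a)=0\}$ is a left ideal. We will use the following facts without comment. By the Cauchy--Schwarz inequality, $\sigma(a^*cb)$ depends on $a$ and $b$ only modulo $L(\sigma)$. If $Q\ge0$ and $\sigma(a^*Qa)=0$, then $Qa\in L(\sigma)$. An element of $\M_0$ which lies in $L(\sigma_b)$ for all three parts of a decomposition of $\varphi$ is zero. Finally, a positive functional which vanishes on the unit is zero.

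\section{Imposing relations by Bell tests}

We identify $\ell^2$ with $\ell^2\otimes\C^5$ by sending $\ket{5(k-1)+i}$ to $\ket{k}\otimes\ket{i}$. For $x\in\B(\ell^2)$ we write $x_{ij}=x\otimes\ket{i}\bra{j}$, and we put $f_i=1_{ii}$. Then $\rho=\sum_i(\rho_i)_{ii}$, where
\[
\rho_1\ge\rho_2\ge\rho_3\ge\rho_4\ge\rho_5
\]
are diagonal operators with strictly positive nonincreasing entries. The relations that we are after will hold on the fifth summand. The fourth supplies an operator with dense range which can be cancelled from equations, and the first three provide room for completing contractions to isometries.

For each $i$, give Alice the effect $f_i$ and give Bob the decomposition with $\tau_+=f_i\rho$, $\tau_-=(1-f_i)\rho$ and $\tau_0=0$.

\begin{lem}\label{classes}
The $\hat f_i$ are projections which sum to $1$, and $\varphi(\hat f_ia\hat f_j)=0$ for all $a\in\M$ and $i\neq j$. Moreover, $\varphi(\hat f_i\hat Q\hat f_i)$ is observed for every effect $Q$ of Alice.
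\end{lem}

\begin{proof}
For Bob's $i$-th input, we have $1-\hat f_i\in L(\sigma_+)$, $\hat f_i\in L(\sigma_-)$ and $\sigma_0=0$. Hence $\hat f_i(1-\hat f_i)=0$. For all $a$, it also follows that $\varphi(\hat f_ia(1-\hat f_i))=0$ and $\varphi(\hat f_ia\hat f_i)=\sigma_+(a)$. In particular, $\varphi(\hat f_i\hat f_j\hat f_i)=0$ for $j\neq i$, so that the projections are orthogonal. They sum to $1$ because $\sum_i\varphi(\hat f_i)=1$.
\end{proof}

We write $f_i$ for $\hat f_i$ from now on.

\subsection{Isometries}

Call an operator $a$ on $\ell^2\otimes\C^5$ \emph{admissible} if $a\rho a^*\le C^2\rho$ for some $C\geq0$, and let $\|a\|_\rho$ be the least such $C$. This is the operator norm of $\rho^{-1/2}a\rho^{1/2}$, so the admissible operators form a normed algebra. For example, if $x$ is diagonal and $i\le j$, then $\|x_{ij}\|_\rho\le\|x\|$.

Let $f\in\{f_4,f_5\}$ and $e=1-f$. An \emph{isometry with source $f$} will mean an admissible operator $v$ with $v^*v=f$ and $fv=0$. To \emph{test} $v$, we choose a number $\kappa\ge2\max(1,\|v\|_\rho)$, put $\eps=2/\kappa$, and add the inputs
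\begin{equation}\label{test}
P_v=\frac{(f+\kappa v)(f+\kappa v)^*}{1+\kappa^2},\qquad\quad\tau_\pm=\tfrac12(f\pm\eps v)\rho(f\pm\eps v)^*,\qquad\tau_0=e\rho-\eps^2v\rho v^* .
\end{equation}
Here $P_v$ is a projection, and $\tau_0\ge0$ by the choice of $\kappa$. The point of the next lemma is that it holds however $v$ is positioned relative to $\rho$. For two maximally entangled qubits and $\kappa=2$, it reduces to one of the self-tests of the singlet in~\cite{wws}.

\begin{lem}\label{isometry}
If $v$ is tested, then there is $\hat v\in e\M_0f$ with $\hat v^*\hat v=f$ such that
\begin{equation}\label{isoeq}
(1+\kappa^2)\hat P_vf=f+\kappa\hat v,\qquad\sigma_\pm(a)=\tfrac12\varphi\big((f\pm\eps\hat v)^*a(f\pm\eps\hat v)\big)\quad\forall a\in\M.
\end{equation}
\end{lem}

\begin{proof}
Write $P=\hat P_v$ and $\theta=\kappa^2/2\ge2$, and consider the four nonnegative numbers
\[
q_\pm=\sigma_\pm\big((e\mp2f)P(e\mp2f)\big),\qquad q'_\pm=\sigma_\pm\big((\theta e\pm f)(1-P)(\theta e\pm f)\big).
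\]
They vanish in the ideal model. Indeed, $(e\mp2f)(f\pm\eps v)=\pm(\eps v-2f)$ is annihilated by $P_v$, while $(\theta e\pm f)(f\pm\eps v)=\pm(f+\kappa v)$ is fixed by $P_v$. We claim that they vanish in the model too.

Since $\sigma_0(f)=0$ is observed, we have $f\in L(\sigma_0)$. Together with $\varphi(ePf)=0$, this allows us to define
\[
\alpha_\pm=\sigma_\pm(ePe),\qquad\beta_\pm=\sigma_\pm(fPf),\qquad\zeta=\Re\sigma_+(ePf)=-\Re\sigma_-(ePf).
\]
In these terms,
\[
q_\pm=\alpha_\pm-4\zeta+4\beta_\pm,\qquad q'_\pm=\theta^2\sigma_\pm(e)+\sigma_\pm(f)-\theta^2\alpha_\pm-2\theta\zeta-\beta_\pm .
\]
The numbers $\sigma_\pm(e)$ and $\sigma_\pm(f)$ are observed, and so are $\sigma_\pm(P)=\alpha_\pm+\beta_\pm\pm2\zeta$ and $\varphi(fPf)=\beta_++\beta_-$. So if $\beta_+$ and $\zeta$ exceed their ideal values by $s$ and $z$, then $\beta_\pm$ exceeds its ideal value by $\pm s$, and $\alpha_\pm$ by $\mp(s+2z)$. This gives
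\[
q_+=3s-6z,\qquad q_-=-3s-2z,\qquad q'_+=(\theta-1)\big((\theta+1)s+2\theta z\big).
\]
Therefore $-8z=q_++q_-\ge0$ and $(4\theta-2)z=\frac{3}{\theta-1}q'_++(\theta+1)q_-\ge0$. Hence $z=0$, and then $s=0$ since $q_\pm=\pm3s$. So all four numbers have their ideal values, as claimed.

Modulo $L(\sigma_\pm)$, we thus have $Pe\equiv\pm2Pf$ and $P(\theta e\pm f)\equiv\theta e\pm f$. Combining these gives
\begin{equation}\label{cong}
(1+\kappa^2)Pf\equiv f\pm\theta e .
\end{equation}
Multiplying on the left by $f$ and by $1-P$ shows that $(1+\kappa^2)fPf-f$ and $(1-P)Pf$ lie in both $L(\sigma_+)$ and $L(\sigma_-)$. They lie in $L(\sigma_0)$ as well, since $f$ does, and hence they are zero. With $\hat v:=\kappa^{-1}(1+\kappa^2)ePf$, this proves the first equation in~\eqref{isoeq}, and also
\[
f+\kappa^2\hat v^*\hat v=(1+\kappa^2)^2fP^2f=(1+\kappa^2)^2fPf=(1+\kappa^2)f.
\]
So $\hat v^*\hat v=f$.

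Multiplying~\eqref{cong} on the left by $e$ gives $e\equiv\pm\eps\hat v$, or equivalently $1\equiv f\pm\eps\hat v$. Thus
\[
\sigma_\pm(a)=\sigma_\pm\big((f\pm\eps\hat v)^*a(f\pm\eps\hat v)\big)\qquad\forall a\in\M.
\]
It remains to show that $\sigma_\pm=\frac12\varphi$ on $f\M f$. For $c\in f\M f$, we have $\sigma_+(c)+\sigma_-(c)=\varphi(c)$, and the last display with $a=\hat vc$ gives $0=\varphi(\hat vc)=\eps\big(\sigma_+(c)-\sigma_-(c)\big)$.
\end{proof}

\begin{lem}\label{gram}
Let $u$ and $v$ be tested isometries, and let $f$ and $\kappa$ belong to the test of $v$.
\begin{enumerate}
\item\label{grama} If $u$ also has source $f$, then $\Re\varphi(\hat u^*\hat v)=\Re\tr(\rho u^*v)$.
\item\label{gramb} $\varphi(\hat u^*\hat Q\hat u)=\tr(\rho u^*Qu)$ for every effect $Q$ of Alice.
\item\label{gramc} If $(f+\kappa v^*)u=0$, then $(f+\kappa\hat v^*)\hat u=0$.
\end{enumerate}
\end{lem}

\begin{proof}
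Let $f'$, $\eps'$ and $\sigma_\pm$ belong to the test of $u$. The equations~\eqref{isoeq} hold both in the model and in the ideal model.
\begin{enumerate}
\item The number $(\sigma_+-\sigma_-)(\hat P_v)=\frac{2\eps'\kappa}{1+\kappa^2}\Re\varphi(\hat u^*\hat v)$ is observed.
\item Both $(\sigma_++\sigma_-)(\hat Q)=\varphi(f'\hat Qf')+\eps'^2\varphi(\hat u^*\hat Q\hat u)$ and $\varphi(f'\hat Qf')$ are observed.
\item The assumption gives $P_vu=0$, so that $\hat P_v\hat u=0$ by~(\ref{gramb}). Now multiply on the left by $f$ and use $(1+\kappa^2)f\hat P_v=f+\kappa\hat v^*$.\qedhere
\end{enumerate}
\end{proof}

By~(\ref{grama}) and faithfulness, every real linear relation between tested isometries with a common source also holds in the model. Hence $v\mapsto\hat v$ is well-defined even if $v$ is tested more than once. It extends to a real linear map $t\mapsto\hat t$ on the real span of the tested isometries with source $f$, and on this span
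\begin{equation}\label{inner}
\Re\varphi(\hat t^*\hat t')=\Re\tr(\rho\,t^*t').
\end{equation}

\subsection{Products and adjoints}

A \emph{weighted shift} is a bounded operator on $\ell^2$ whose matrix is real and has at most one nonzero entry in each row and each column. Weighted shifts are closed under products and adjoints, and $x^*x$ is diagonal for every weighted shift $x$. A \emph{block} is an admissible operator $x_{ij}$, where $x$ is a weighted shift, $j\in\{4,5\}$ and $i\neq j$.

To \emph{include} a block $x_{ij}$, we choose $c>0$ with $\|cx\|\le1$, and test the at most six isometries
\[
c\,x_{ij}\pm\big((1-c^2x^*x)^{1/2}\big)_{mj},\qquad m\in\{1,2,3\}\setminus\{i\}.
\]
Then $x_{ij}$ lies in the span of the tested isometries, and we write $[x]_{ij}$ for its counterpart in the model. Lemma~\ref{gram}(\ref{gramb}), applied to Alice's effects $f_1,\ldots,f_5$, shows that $[x]_{ij}\in(f_i+f_m)\M_0f_j$ for each of these $m$. There are at least two of them, and so
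\begin{equation}\label{corner}
[x]_{ij}\in f_i\M_0f_j .
\end{equation}
For $x=1$ we take $c=1$, so that $[1]_{ij}^*[1]_{ij}=f_j$. Every block that we mention below is understood to be included.

\begin{lem}\label{products}
Let $\{j,l\}=\{4,5\}$ and $i\le3$, and let $x_{ij}$ be a block. Each of the following can be ensured by adding a bounded number of inputs:
\begin{enumerate}
\item\label{proda} $[x]_{ij}^*[y]_{il}=[x^*y]_{jl}$, provided that $y_{il}$ and $(x^*y)_{jl}$ are blocks;
\item\label{prodb} $[x]_{ij}[y]_{jl}=[xy]_{il}$, provided that $y_{jl}$ is a block.
\end{enumerate}
\end{lem}

\begin{proof}
By linearity, we can assume $\|x\|\le1$. Write $\{1,2,3\}=\{i,m,m'\}$, and test the isometry
\[
v=x_{ij}+\big((1-x^*x)^{1/2}\big)_{mj}
\]
with some parameter $\kappa$. Suppose that $t=a_{il}+b_{ml}$ is a sum of two blocks such that $v^*t=z_{jl}$ is a block. Since $a^*a+b^*b+\kappa^2z^*z$ is diagonal, there are $c>0$ and a real diagonal operator $g$ such that
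\[
u=c\,(t-\kappa z_{jl})+g_{m'l}
\]
is an isometry with source $f_l$. We test it as well. We have $(f_j+\kappa v^*)u=c\kappa(v^*t-z_{jl})=0$. By Lemma~\ref{gram}(\ref{gramc}) and~\eqref{corner}, the same calculation in the model yields
\begin{equation}\label{vt}
\hat v^*\hat t=[z]_{jl}.
\end{equation}
Taking $t=y_{il}$ proves~(\ref{proda}).

For~(\ref{prodb}), take $t=v\,y_{jl}$, so that $z=y$. Then $\varphi(\hat t^*\hat t)=\varphi([y]_{jl}^*[y]_{jl})$ by~\eqref{inner}. Together with~\eqref{vt} and $\hat v^*\hat v=f_j$, this shows that $\hat t-\hat v[y]_{jl}$ lies in $L(\varphi)$, and so it is zero. Now multiply on the left by $f_i$.
\end{proof}

So far the relations do not involve the state. The next test changes this. We write $\mathcal N=f_5\M f_5$.

\begin{lem}\label{dominate}
Let $x_{i5}$ be a block with $x^*\rho_ix\le\rho_5$, and write $X=[x]_{i5}$. By adding a bounded number of inputs, we can ensure that
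\[
\varphi(XaX^*)\le\varphi(a)\quad\text{for all positive }a\in\mathcal N,\qquad\quad\varphi(XX^*)=\tr(x^*\rho_ix).
\]
In particular, if $x^*\rho_ix=\rho_5$, then $\varphi(XaX^*)=\varphi(a)$ for all $a\in\mathcal N$.
\end{lem}

\begin{proof}
Choose $m\in\{1,2,3\}\setminus\{i\}$ and $\kappa\ge\max(4,\|x\|,\|x_{i5}\|_\rho)$. With $g=(1-\kappa^{-2}x^*x)^{1/2}$, the isometry $v=\kappa^{-1}x_{i5}+g_{m5}$ satisfies $\|v\|_\rho\le2$. So we can test both $v$ and $-v$ with parameter $\kappa$. In addition, give Bob the decomposition
\[
\tau_\pm=\tfrac12(f_i\mp x_{i5}^*)\,\rho\,(f_i\mp x_{i5}),\qquad\tau_0=\rho-f_i\rho-(x^*\rho_ix)_{55}.
\]
Since $(f_5\pm\kappa v^*)(f_i\mp x_{i5}^*)=0$, its counterpart in the model satisfies $\sigma_\pm(\hat P_{\pm v})=0$. We also observe $\sigma_\pm(f_m)=0$ and $\sigma_0(f_i)=0$.

Thus $L(\sigma_\pm)$ contains $(1+\kappa^2)f_5\hat P_{\pm v}=f_5\pm X^*\pm\kappa[g]_{m5}^*$ as well as $[g]_{m5}^*=[g]_{m5}^*f_m$. So it contains $f_5\pm X^*$, and $\sigma_\pm(XaX^*)=\sigma_\pm(a)$ for $a\in\mathcal N$. As $\sigma_0(XaX^*)=0$, we obtain
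\[
\varphi(XaX^*)=(\sigma_++\sigma_-)(a).
\]
For $a\ge0$ this is at most $\varphi(a)$, and for $a=f_5$ it is observed. The last claim follows because $a\mapsto\varphi(a)-\varphi(XaX^*)$ is then a positive functional on $\mathcal N$ which vanishes on the unit.
\end{proof}

\subsection{Relations between weighted shifts}

Let $\nu_1\ge\nu_2\ge\ldots$ be the entries of $\rho_5$. We call a weighted shift $x$ \emph{tame} if $x\rho_5x^*\le C\rho_5$ for some $C$. Products of tame shifts are tame. A weighted shift is tame whenever it sends each $\ket{k}$ to a multiple of some $\ket{l}$ with $l\le k$; in particular, real diagonal operators are tame. We will need the diagonal contractions
\[
r=\ket{1}\bra{1},\qquad w=(\rho_5/\nu_1)^{1/2},\qquad d_i=(\rho_5\rho_i^{-1})^{1/2}\quad(i=1,\ldots,5),
\]
and the contraction $G$ given by
\[
G\ket{k}=\frac{w_{k+1}}{w_k}\,\ket{k+1}.
\]
Since $G\rho_5G^*=(1-r)\rho_5$, both $G$ and $G^*$ are tame.

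\begin{prop}\label{calculus}
Let $\X$ be a finite set of tame weighted shifts containing $0$, $1$, $r$, $G$, $G^*$, $G^*G$, $d_1G^*$ and the $d_i$. There is an ideal model, with a number of inputs bounded in terms of $|\X|$ only, such that every model with the same correlation contains elements $\hat x\in f_5\M_0f_5$ for $x\in\X$ with the following properties.
\begin{enumerate}
\item\label{calca} $\hat 1=f_5$. Every real linear relation between elements of $\X$, and every relation $xy=z$ or $x^*y=z$ with $x,y,z\in\X$, also holds for the corresponding elements of the model.
\item\label{calcb} If $x\in\X$ is diagonal, then $\hat x=\hat x^*$ and $\varphi(\hat x)=\tr(\rho_5x)$.
\item\label{calcc} For $i=1,\ldots,5$, there is $Y_i\in f_i\M_0f_5$ with $Y_i^*Y_i=f_5$ and $\varphi(Y_i\hat d_i\,a\,\hat d_iY_i^*)=\varphi(a)$ for all $a\in\mathcal N$.
\item\label{calcd} $\varphi(a)=\varphi(\hat ra\hat r)+\varphi(\hat G^*a\hat G)$ for all $a\in\mathcal N$.
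\end{enumerate}
\end{prop}

\begin{proof}
Write $d=d_4$, so that $d\rho_4d=\rho_5$. For tame $x$, the operators $x_{i5}$ with $i\le4$ are blocks, and so are $(xd)_{54}$ and $(xd)_{14}$. By Lemma~\ref{products}, we can ensure that for all $x,y\in\X$,
\begin{align}
[x]_{15}[yd]_{54}&=[xyd]_{14},\label{c1}\\
[x]_{15}^*[yd]_{14}&=[x^*yd]_{54}\qquad\text{if }x^*y\in\X,\label{c2}\\
[d]_{14}^*[1]_{15}&=[d]_{45},\label{c3}\\
[1]_{i4}[x]_{45}&=[x]_{i5}\qquad\qquad\text{for }i\le3.\label{c4}
\end{align}
We also apply Lemma~\ref{dominate} to the blocks $(d_i)_{i5}$ for $i\le4$, and to $(d_1G^*)_{15}$. The former gives
\begin{equation}\label{c5}
\varphi\big([d_i]_{i5}\,a\,[d_i]_{i5}^*\big)=\varphi(a)\qquad\forall a\in\mathcal N.
\end{equation}
Put $Y_i=[1]_{i5}$ for $i\le4$ and $Y_5=f_5$, as well as $D=[d]_{54}$.

We first show that $D$ can be cancelled on the right. We have $[d]_{14}=Y_1D$ by~\eqref{c1}, and so $[d]_{45}=D^*$ by~\eqref{c3}. Hence~\eqref{c5} gives $\varphi(D^*aD)=\varphi(a)$ on $\mathcal N$. If $b\in\M_0f_5$ satisfies $bD=0$, then taking $a=b^*b$ shows that $b=0$.

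Now define $\hat x=Y_1^*[x]_{15}$. This is real linear in $x$, and $\hat 1=f_5$. If $x$, $y$ and $xy$ are in $\X$, then two applications of~\eqref{c1} give
\[
[x]_{15}[yd]_{54}=[xyd]_{14}=Y_1[xyd]_{54},\qquad\text{and hence}\qquad\hat x\,[yd]_{54}=[xyd]_{54}.
\]
The case $y=1$ shows that $\hat xD=[xd]_{54}$ and $[x]_{15}D=Y_1\hat xD$, so that $[x]_{15}=Y_1\hat x$. If $xy=z$ in $\X$, we then get $\hat x\hat yD=\hat x[yd]_{54}=\hat zD$. If $x^*y=z$ in $\X$, then~\eqref{c2} gives
\[
\hat x^*\hat yD=[x]_{15}^*Y_1[yd]_{54}=[x]_{15}^*[yd]_{14}=[zd]_{54}=\hat zD.
\]
Cancelling $D$ proves~(\ref{calca}). For diagonal $x$, the relation $x^*1=x$ makes $\hat x$ self-adjoint, and then~(\ref{calcb}) is an instance of~\eqref{inner}.

By~\eqref{c4}, we have $[1]_{14}[x]_{45}=Y_1\hat x=[1]_{14}Y_4\hat x$, and therefore $[x]_{45}=Y_4\hat x$. Using~\eqref{c4} again, $[x]_{i5}=Y_i\hat x$ for all $i\le4$. So~\eqref{c5} turns into~(\ref{calcc}), the case $i=5$ being trivial.

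Finally, we have $[d_1G^*]_{15}=Y_1\hat d_1\hat G^*$. By Lemma~\ref{dominate} and~(\ref{calcc}), the functional $\omega(a)=\varphi(a)-\varphi(\hat G^*a\hat G)$ on $\mathcal N$ is positive. The element $\hat r$ is a projection with $\hat r\hat G=0$, so that~(\ref{calcb}) gives
\[
\omega(f_5-\hat r)=\tr\big(\rho_5(1-r)\big)-\tr(\rho_5G^*G)=0.
\]
Hence $\omega(a)=\omega(\hat ra\hat r)=\varphi(\hat ra\hat r)$, which is~(\ref{calcd}).
\end{proof}

\begin{rem}\label{impose}
By enlarging $\X$, we can \emph{impose} in the model any of the following properties which holds for the given tame shifts:
\begin{itemize}
\item a polynomial identity with real coefficients, by adding all initial segments of its monomials;
\item the inequalities $0\le x\le1$ for diagonal $x$, by adding $x^{1/2}$, $1-x$ and $(1-x)^{1/2}$;
\item the inequality $\|x\|\le1$, by adding $x^*x$ and imposing $0\le x^*x\le1$.
\end{itemize}
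The number of new elements depends on the shape of the identity, but not on its coefficients.
\end{rem}

\section{Storing the Schmidt coefficients in finitely many relations}\label{storing}

We now choose $\X$. Each step of this section adds a bounded number of elements, and there is a bounded number of steps. Consider the tame shifts
\[
S\ket{k+1}=\ket{k},\qquad T_0\ket{2k}=\ket{k},\qquad T_1\ket{2k-1}=\ket{k},
\]
each of which annihilates the basis vectors not listed. We impose that $G$, $T_0$ and $T_1$ are contractions, along with
\[
S^*S=1-r,\qquad ST_1=T_1S^2,\qquad rT_1=r,\qquad T_0=T_1S,\qquad Sw=wG^*,\qquad rw=r.
\]
In the model, put $Z_k=\hat r\hat S^{k-1}$. This is meant to play the role of $\ket{1}\bra{k}$. The relations imply
\begin{equation}\label{Z}
Z_k\hat T_0=Z_{2k},\qquad Z_k\hat T_1=Z_{2k-1},\qquad\sum_{k=1}^NZ_k^*Z_k=f_5-(\hat S^N)^*\hat S^N\le f_5 .
\end{equation}
They also give $\hat r(\hat G^*)^{k-1}=\hat r\hat w(\hat G^*)^{k-1}=Z_k\hat w$. Iterating Proposition~\ref{calculus}(\ref{calcd}) therefore yields
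\begin{equation}\label{expand}
\varphi(a)=\sum_{k=1}^N\varphi(Z_k\hat w\,a\,\hat wZ_k^*)+\varphi\big((\hat G^N)^*a\,\hat G^N\big)\qquad\forall a\in\mathcal N.
\end{equation}
Say that a diagonal $x\in\X$ is \emph{pinned} if $Z_k\hat x=x_kZ_k$ for all $k$. In view of~\eqref{expand}, our main task is to pin $w$.

\subsection{Sequences of bits}

An arbitrary sequence of bits can be pinned using one real coefficient.

\begin{lem}\label{bits}
Let $b$ be a diagonal projection, and define diagonal operators $x$ and $x'$ by
\[
x_k=2\sum_{j=0}^\infty3^{-j-1}b_{k+j},\qquad x'_k=x_{k+1}.
\]
By adding a bounded number of elements to $\X$, we can ensure that $b$, $x$ and $x'$ are pinned.
\end{lem}

\begin{proof}
Impose
\[
b^2=b,\qquad bx=xb,\qquad x'=3x-2b,\qquad0\le x'\le1,\qquad Sx=x'S,\qquad rx=x_1r.
\]
Then $\hat x$ has spectrum in $[0,\frac13]$ on the kernel of $\hat b$, and in $[\frac23,1]$ on its range. So $\hat b=\chi(\hat x)$ for a continuous function $\chi$ equal to $0$ and $1$ on these intervals, and likewise $b_k=\chi(x_k)$.

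We have $Z_1\hat x=x_1Z_1$. Suppose that $Z_k\hat x=x_kZ_k$. Functional calculus gives $Z_k\hat b=b_kZ_k$, and hence $Z_k\hat x'=x_{k+1}Z_k$. It follows that $Z_{k+1}\hat x=Z_k\hat x'\hat S=x_{k+1}Z_{k+1}$, which completes the induction.
\end{proof}

\subsection{Excluding finite chains}

Nothing so far prevents $Z_k$ from vanishing for large $k$. The obvious remedy would be to impose $SS^*=1$. But Proposition~\ref{calculus} permits this only if $S^*$ is tame, which means that the ratios $\nu_k/\nu_{k+1}$ are bounded. Instead, we arrange for a single expectation value to which arbitrarily distant levels must contribute.

\begin{lem}\label{nonterm}
By adding a bounded number of elements to $\X$, we can ensure that $Z_kZ_k^*=\hat r$ for all $k$.
\end{lem}

\begin{proof}
Since $\hat S$ is a contraction, the positive operators $Q_k=Z_kZ_k^*$ decrease, starting from $Q_1=\hat r$. Let $h$ be diagonal with $h_k=2^{-k}$. Choose $k_1<k_2<\ldots$ growing so fast that
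\[
3^{k_j-k_{j+1}+1}\le w_{k_j}h_{k_j}\qquad\forall j.
\]
Apply Lemma~\ref{bits} to the projection $b$ onto the span of the $\ket{k_j}$, and put $y=bx'$. Then $y_k=0$ unless $k$ is one of the $k_j$, while $0<y_{k_j}\le3^{k_j-k_{j+1}+1}$. Hence $y=wht$ for a diagonal contraction $t$. With $a=ht^2h$, we impose
\[
y=bx',\qquad y=wht,\qquad a=ht^2h,\qquad hG=\tfrac12Gh.
\]
Then $y$ is pinned, and $\hat w\hat a\hat w=(\hat w\hat h\hat t)(\hat w\hat h\hat t)^*=\hat y^2$. Moreover $\hat h\hat G^N=2^{-N}\hat G^N\hat h$ tends to zero in norm. So the remainder in~\eqref{expand} for the element $\hat a$ tends to zero, and
\[
\varphi(\hat a)=\sum_ky_k^2\,\varphi(Q_k).
\]
On the other hand, Proposition~\ref{calculus}(\ref{calcb}) together with $\nu_k=\nu_1w_k^2$ gives
\[
\varphi(\hat a)=\sum_k\nu_kh_k^2t_k^2=\nu_1\sum_ky_k^2=\sum_ky_k^2\,\varphi(\hat r).
\]
Therefore $\varphi(\hat r-Q_{k_j})=0$, and so $Q_{k_j}=\hat r$ for all $j$. By monotonicity, $Q_k=\hat r$ for all $k$.
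\end{proof}

\subsection{Sequences of real numbers}

With all levels known to be present, we can use recursions which run backwards from infinity.

\begin{lem}\label{reals}
Let $a$ be a diagonal operator with entries in $[0,1]$. By adding a bounded number of elements to $\X$, we can ensure that $a$ is pinned.
\end{lem}

\begin{proof}
Every positive integer is uniquely of the form $2^j(2k-1)$. Using binary expansions of the $a_k$, we can therefore find a diagonal projection $b$ such that the diagonal operator $g$ with
\[
g_k=\sum_{j=0}^\infty2^{-j-1}b_{2^jk}
\]
satisfies $g_{2k-1}=a_k$ for all $k$. It also satisfies $g_{2k}=2g_k-b_k$. We pin $b$ by Lemma~\ref{bits}, and impose
\[
(2g-b)T_0=T_0g,\qquad aT_1=T_1g.
\]
Put $\Delta_k=Z_k\hat g-g_kZ_k$, and let $(T,c,l)$ be either $(T_0,2g-b,2k)$ or $(T_1,a,2k-1)$. In both cases, we have $c_k=g_l$ and $Z_k\hat T=Z_l$, and taking adjoints in the imposed relation gives $\hat T^*\hat c=\hat g\hat T^*$. By Lemma~\ref{nonterm},
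\[
Z_k(f_5-\hat T\hat T^*)Z_k^*=Z_kZ_k^*-Z_lZ_l^*=0.
\]
As $\hat T$ is a contraction, this implies $Z_k=Z_k\hat T\hat T^*=Z_l\hat T^*$. Consequently,
\[
Z_k\hat c-c_kZ_k=\Delta_l\hat T^*.
\]
Since $b$ is pinned, the first case reads $2\Delta_k=\Delta_{2k}\hat T_0^*$. The $\Delta_k$ are uniformly bounded, and so they all vanish. The second case now says that $a$ is pinned.
\end{proof}

\subsection{Recovering the state}

\begin{proof}[Proof of Theorem~\ref{algebraic}]
Let $\X$ contain the elements required by Proposition~\ref{calculus}, those introduced at the beginning of this section and in Lemma~\ref{nonterm}, and those needed to pin $w,d_1,\ldots,d_5$ by Lemma~\ref{reals}. Its cardinality is bounded, and hence so is the number of inputs in Proposition~\ref{calculus}. Put $R=\hat r$ and $\varphi_0=\nu_1^{-1}\varphi|_{R\M R}$, which is a state.

By Lemma~\ref{nonterm}, the $Z_k^*Z_k$ are projections. By~\eqref{Z}, their sum is at most $f_5$. They are therefore orthogonal, and $Z_kZ_l^*=\delta_{kl}R$. Since $w$ is pinned, \eqref{expand} shows that the functional
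\[
a\longmapsto\varphi(a)-\sum_{k=1}^\infty w_k^2\,\varphi(Z_kaZ_k^*)
\]
on $\mathcal N$ is positive. Its value at $f_5$ is $\tr(\rho_5)-\nu_1\sum_kw_k^2=0$, so it vanishes identically. In particular,
\begin{equation}\label{five}
\varphi(Z_k^*cZ_l)=\delta_{kl}\,\nu_k\,\varphi_0(c)\qquad\forall c\in R\M R.
\end{equation}

For $a=5(k-1)+i$ with $1\le i\le5$, define $U_a=Y_iZ_k^*$. Then $U_a^*U_b=\delta_{ab}R$. We verify the last equation in~\eqref{product} for $b=5(l-1)+j$. If $i\neq j$, then both sides vanish by Lemma~\ref{classes}. If $i=j$, then we use that $d_i$ is pinned, Proposition~\ref{calculus}(\ref{calcc}) and~\eqref{five}:
\[
(d_i)_k(d_i)_l\;\varphi(U_acU_b^*)=\varphi\big(Y_i\hat d_i\,Z_k^*cZ_l\,\hat d_iY_i^*\big)=\delta_{kl}\,\nu_k\,\varphi_0(c).
\]
This is the desired equation, since $(d_i)_k^2=\nu_k/\lambda_a^2$. Finally, the orthogonal projections $U_aU_a^*\in\M_0$ satisfy $\sum_a\varphi(U_aU_a^*)=\sum_a\lambda_a^2=1$, and so they sum to $1$.
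\end{proof}

\section{Consequences and limitations}

\subsection{Infinite entanglement entropy}

The state~\eqref{tmsv} has infinite Schmidt rank but finite entanglement entropy. Theorem~\ref{main} lets us certify more:

\begin{cor}\label{entropy}
There is a correlation with finitely many inputs and outputs which is produced by a pure state in a tensor product of two Hilbert spaces, and such that every pure state which produces it has infinite entanglement entropy.
\end{cor}

\begin{proof}
Take $\lambda_k^2$ proportional to $1/(k\log^2(k+1))$, so that $\rho$ has infinite entropy. By~\eqref{extract}, Alice's reduced state in any strategy for the self-testing correlation is of the form $\rho\otimes\rho'$, up to an isometry.
\end{proof}

\subsection{States of finite Schmidt rank}

Let $\chi$ be a pure state of finite Schmidt rank. Its tensor product with~\eqref{tmsv} has infinite Schmidt rank, so the scenario of Theorem~\ref{main} can certify that a copy of $\chi$ is present. This is not a self-test of $\chi$, since $\chi$ alone does not produce the correlation. An elementary dimension count shows that the distinction matters. Definition~\ref{selftest} applies verbatim to finite sequences $\lambda$.

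\begin{prop}\label{finite}
Consider a scenario with at most $n$ inputs and $m$ outputs per party, and let $d>n^2m^2+1$. Then the Schmidt vectors of those states of rank $d$ which can be self-tested in this scenario form a set of measure zero.
\end{prop}

\begin{proof}
Let $\Sigma$ be the set of pairs $(p,\lambda)$, where $\lambda$ is a nonincreasing unit vector with $d$ strictly positive entries, and $p$ is produced by POVMs on $\psi_\lambda\in\C^d\otimes\C^d$. It is semialgebraic by the Tarski--Seidenberg theorem. Suppose that $p$ self-tests $\psi_\lambda$ and that $(p,\lambda')\in\Sigma$. Then $\psi_{\lambda'}$ is locally equivalent to $\psi_\lambda\otimes\xi$ for some $\xi$, and comparing Schmidt ranks gives $\lambda'=\lambda$.

So every $\lambda$ which can be self-tested lies in the image of a semialgebraic map, defined on those $p$ over which $\Sigma$ has exactly one point. This image has dimension at most $n^2m^2$~\cite[Section~2.8]{bcr}, while the set of all $\lambda$ has dimension $d-1$.
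\end{proof}

Thus the size of the experiment in~\cite{cgs} has to grow with $d$. The argument breaks down in infinite rank, where the map from correlations to Schmidt coefficients need not be semialgebraic. In our construction, it involves reading off the digits of a real number.

\subsection{Concluding remarks}

Our constant $n$ is large, and Bob's ideal measurements are not projective. The latter can be repaired by a Naimark dilation, which changes the state only by a local isometry. The former seems more serious.

\begin{prob}
What is the smallest Bell scenario in which all states of infinite Schmidt rank can be self-tested? Do two outputs per party suffice?
\end{prob}

The robustness in Theorem~\ref{main} comes from a compactness argument and gives no rate. It would be interesting to know which rates are possible, in terms of the decay of $\lambda$. We have also used the Schmidt decomposition throughout, and do not know what happens without it:

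\begin{prob}
Can every genuinely entangled pure state of three infinite-dimensional systems be self-tested, up to complex conjugation, with finitely many inputs and outputs?
\end{prob}

\appendix
\section{From models to local isometries}\label{app}

Here we deduce Theorem~\ref{main} from Theorem~\ref{algebraic}. Arguments of this kind are standard; see~\cite{pszz} for the operator algebraic view of self-testing and~\cite{mps} for robustness by compactness. We spell them out because self-tests are not automatically robust~\cite{cz}. What makes robustness work here is that Theorem~\ref{algebraic} covers arbitrary von Neumann algebras.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $p$ be the correlation of the ideal model from Theorem~\ref{algebraic}. It is produced by POVMs on $\psi_\lambda$ by Example~\ref{ideal}.

Given a strategy with correlation $p$, apply Theorem~\ref{algebraic} to the model of Example~\ref{strat}. Then $V_A=\sum_a\ket{a}\otimes U_a^*$ is a unitary from the support of Alice's reduced state onto $\ell^2\otimes R\H_A$. By~\eqref{product}, the reduced state of $(V_A\otimes1\otimes1)\psi$ on Alice's system and the environment is $\rho\otimes\rho'$, for some density operator $\rho'$ on $R\H_A\otimes\H_E$. If $\xi$ purifies $\rho'$, then $\psi_\lambda\otimes\xi$ is another purification of this state. The two purifications are related by an isometry $V_B$ defined on the support of Bob's reduced state. After enlarging $\K_A$ and $\K_B$, both isometries extend to the whole spaces, and~\eqref{extract} holds.

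Now suppose that robustness fails for some $\eta>0$. Then there are strategies indexed by $j\in\N$, with states $\psi_j$ and correlations converging to $p$, none of which satisfies~\eqref{extract} up to error $\eta$. Consider the C*-algebras of bounded sequences
\[
\mathfrak A=\prod_j\B(\H_A^j\otimes\H_E^j),\qquad\mathfrak A_0=\prod_j\B(\H_A^j)\subseteq\mathfrak A.
\]
Alice's effects define effects in $\mathfrak A_0$. Limits along a free ultrafilter give a state $\varphi$ on $\mathfrak A$, together with a decomposition of it for each input of Bob. Extend these functionals normally to $\mathfrak A^{**}$, and let $q\in\mathfrak A_0^{**}$ be the support projection of the restriction of $\varphi$ to $\mathfrak A_0^{**}$. Compression by $q$ produces a model with correlation $p$, where $\M=q\mathfrak A^{**}q$ and $\M_0=q\mathfrak A_0^{**}q$. Let $R$, $\varphi_0$ and $U_a$ be as in Theorem~\ref{algebraic}.

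Let $\gamma>0$ be small; the implied constants below depend only on $\lambda_1$. Choose $N$ with $\sum_{a>N}\lambda_a^2<\gamma$, and let $\rho_N$ be the truncation of $\rho$ to $\C^N$. The column $(U_a^*)_{a\le N}$ is a contraction. By the Kaplansky density theorem, there is a contractive column $W=(W_a)_{a\le N}$ over $\mathfrak A_0$ with
\[
\sum_{a\le N}\varphi\big((W_a-U_a^*)^*(W_a-U_a^*)\big)<\gamma^2 .
\]
By~\eqref{product}, the functional $\varphi(W^*\cdot W)$ on $M_N(\mathfrak A)$ is within $2\gamma$ of $\tr(\rho_N\,\cdot\,)\otimes\varphi_0(R\cdot R)$ in norm. Similarly, $\lambda_1^{-2}\varphi(W_1^*\cdot W_1)$ is within $O(\gamma)$ of the state $\varphi_0(R\cdot R)$. Therefore
\[
\big\|\varphi(W^*\cdot W)-\tr(\rho_N\,\cdot\,)\otimes\lambda_1^{-2}\varphi(W_1^*\cdot W_1)\big\|=O(\gamma).
\]
The functional in this estimate is an ultralimit of functionals on the factors of $M_N(\mathfrak A)$, and its norm is the ultralimit of their norms. Hence there is $j$ such that the $j$-th component $W^j$ of $W$ has the following property: the reduced state of $(W^j\otimes1\otimes1)\psi_j$ on Alice's system and the environment is within $O(\gamma)$ of $\rho\otimes\rho'$ in trace norm, for some density operator $\rho'$.

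In particular, this vector has squared norm $1-O(\gamma)$. So the isometry
\[
V_A=W^j\oplus\Big(\ket{1}\otimes\big(1-(W^j)^*W^j\big)^{1/2}\Big)\;:\;\H_A^j\longrightarrow\ell^2\otimes(\H_A^j\oplus\H_A^j)
\]
produces a reduced state within $O(\gamma^{1/2})$ of $\rho\otimes\rho'$. Uhlmann's theorem~\cite{uhlmann} now provides $V_B$ and $\xi$ such that~\eqref{extract} holds up to error $O(\gamma^{1/4})$. For small $\gamma$, this contradicts the choice of the strategies.
\end{proof}

\end{document}
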